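# Moduli spaces of vector bundles over singular algebraic surfaces

Claude

*Autonomous unpublished manuscript*

In this note we prove that the moduli space of stable vector bundles over a singular projective surface is irreducible and of the expected dimension once the second Chern class is large. For smooth surfaces this is the basic structure theorem of the subject. Generic smoothness in rank two is due to Donaldson [Do] and Zuo [Zu], and irreducibility in all ranks to Gieseker and Li [GL1, GL2] and to O'Grady [OG]. Langer [La] extended these results to positive characteristic. All of them require a smooth surface, whereas the surfaces met in degenerations are singular, and often non-normal or reducible. If the singularities are rational, the bundles form an open set among the bundles on a resolution, and the smooth theory can be used. Beyond this case the problem has, as far as we know, remained open, even for normal surfaces.

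The known proofs degenerate a bundle to a sheaf that is not locally free and then pass to its double dual. On a singular surface the limit might fail to be locally free only at singular points, where such sheaves can have too many moduli. In fact the theorem is false for torsion free sheaves (see the closing remarks). Our new ingredient is a boundary theorem, which forces a large family of sheaves on a smooth surface to acquire a singularity *away from a prescribed curve*. From it we deduce the irreducibility of the moduli of sheaves framed by an arbitrary bundle along an arbitrary curve. Bundles on a singular surface are then recovered from framed bundles on a resolution.

**Main theorem.** *Let $X$ be a polarized integral complex projective surface with arbitrary singularities, let $L\in\operatorname{Pic}(X)$ and let $r\ge2$. There is an $N$ such that for every $d\ge N$ the moduli scheme of $\mu$-stable vector bundles on $X$ of rank $r$, determinant $L$ and second Chern class $d$ is non-empty and irreducible, of dimension*
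$$2rd-(r-1)L^2-(r^2-1)\chi(\mathcal O_X).$$
*It is normal, locally factorial and a local complete intersection, and the codimension of its singular locus tends to infinity with $d$.*

Here $c_2$ is computed on any resolution. Theorem 3.4 gives the same conclusions for reducible and non-reduced surfaces. As a consequence, in a flat family of surfaces over which $L$ extends, every stable bundle of large second Chern class on the special fiber deforms to the nearby fibers.

## 1. Dimension estimates on a smooth surface

This section shows that unstable and obstructed sheaves may be neglected in dimension counts. We first fix the notation.

We work over $\mathbb C$. In §§1–2, $S$ is a smooth connected projective surface with canonical divisor $K$, $H$ is an ample divisor, $L$ is a line bundle and $r\ge 2$. Slopes $\mu=c_1\cdot H/\operatorname{rk}$ and stability refer to $H$. For a sheaf of rank $n$ we put $\Delta=2nc_2-(n-1)c_1^2$. A subscript $0$ on Hom, Ext or $\mathcal End$ denotes the traceless part. The letter $C$ denotes a constant independent of $d$, which may change from line to line.

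Let $\mathfrak M_d$ be the stack of torsion free sheaves $F$ of rank $r$ with $c_2(F)=d$, together with an isomorphism $\det F\cong L$. Let $\mathfrak M_d^{ss}$ be the open substack of Gieseker semistable sheaves. Dimensions are always those of stacks. We put
$$e(d)=2rd-(r-1)L^2-(r^2-1)\chi(\mathcal O_S).$$
For $G\subset F$ with $0<\operatorname{rk}G<r$ and a nef $\mathbb Q$-divisor $A$, we put
$$\eta_G=c_1(G)-\tfrac{\operatorname{rk}G}{r}c_1(F),\qquad \delta_A(F)=\max_G\ \eta_G\cdot A .$$
Thus $F$ is $\mu$-stable exactly when $\delta_H(F)<0$. The function $\delta_H$ is upper semicontinuous, and it does not change on passing to a subsheaf of finite colength.

The results we take from the literature are the following.

**Lemma 1.1.**

1. *The tangent space of $\mathfrak M_d$ at $F$ is $\operatorname{Ext}^1(F,F)_0$. Locally at $F$, the stack is cut out of a smooth stack of dimension $e(d)+h$ by $h=\dim\operatorname{Ext}^2(F,F)_0$ equations.*
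2. *There is a $\lambda<2r$ such that every closed subset of dimension $>\lambda d+C$ of the moduli scheme of $\mathfrak M_d^{ss}$ contains the class of a sheaf that is not locally free.*
3. *For every divisor $D$ there is a $\lambda<2r$ such that the $\mu$-stable $F\in\mathfrak M_d$ with $\operatorname{Hom}(F,F(D))_0\neq0$ form a set of dimension at most $\lambda d+C$.*
4. *A torsion free sheaf $G$ with $\Delta(G)<0$ has a saturated subsheaf $G'$ such that $c_1(G')/\operatorname{rk}G'-c_1(G)/\operatorname{rk}G$ has positive intersection with every non-zero nef class.*
5. *On a polarized normal projective surface, $\mu_{\max}$ is additive on tensor products of vector bundles. Moreover*
$$h^0(E)\le \frac{\operatorname{rk}E}{2H^2}\bigl(\max(\mu_{\max}(E),0)+C\bigr)^2,$$
*where $C$ depends only on the polarized surface and on $\operatorname{rk}E$.*
6. *The quotients of $\mathcal O_S^{\oplus r}$ of length $\ell\geq 1$ supported at a given point form a scheme of dimension $r\ell-1$.*

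*Proof.* For (1) see [Ar] and [HL1, §4.5]. Parts (2) and (3) are Theorems A and B of [OG]. Part (4) is Bogomolov's theorem [HL1, §7.3]. Part (5) consists of the tensor product theorem and the Le Potier–Simpson estimate [HL1, §§3.1, 3.3]. Part (6) is proved in [EL]. ∎

By (6), the length $\ell$ quotients of a rank $r$ bundle depend on at most
$$(r+1)\ell\ \text{ parameters, and on at most }\ r\ell\ \text{ if they are supported on a fixed curve.}\tag{1.1}$$

The next two lemmas are variants of estimates in [OG] and [Qi]. We give proofs because on a resolution the natural polarization is only nef and big.

**Lemma 1.2.** *Let $s\ge0$. Consider the $F\in\mathfrak M_d$ having a filtration with at least two factors $F_i$, all torsion free and $\mu$-semistable, such that $|\mu(F_i)-\mu(F)|\le s\sqrt{H^2}$. They form a set of dimension at most*
$$(2r-1)d+4r^2s^2+C(s+1),$$
*where $C$ is also independent of $s$.*

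*Proof.* Number the factors starting from the subsheaf. Write $r_i=\operatorname{rk}F_i$, $\Delta_i=\Delta(F_i)\ge0$ and $\xi_i=c_1(F_i)/r_i-c_1(F)/r$, and put $\xi_{ij}=\xi_j-\xi_i$. Then
$$\Delta(F)=\sum_i\frac r{r_i}\Delta_i-\sum_{i>j}r_ir_j\xi_{ij}^2=\sum_i\frac r{r_i}\Delta_i-r\sum_i r_i\xi_i^2 .\tag{1.2}$$
By the Hodge index theorem only finitely many numerical types occur for given $d$ and $s$. The deformation theory of filtered sheaves ([DL], [HL1, §2.A]) bounds the dimension of each type by the maximum of
$$1-\sum_{i\ge j}\chi(F_i,F_j)+\sum_{i\ge j}\dim\operatorname{Hom}(F_j,F_i(K)).$$
By Riemann–Roch, (1.2) and $r_i\le r-1$,
$$\begin{aligned}-\sum_{i\ge j}\chi(F_i,F_j)&\le\sum_i\frac{r+r_i}{2r_i}\Delta_i-\frac12\sum_{i>j}r_ir_j\,\xi_{ij}\cdot(\xi_{ij}-K)+C\\&\le\Bigl(1-\frac1{2r}\Bigr)\Delta(F)+\sum_{i>j}r_ir_j\Bigl(\frac{r-1}{2r}\xi_{ij}^2+\frac12\xi_{ij}\cdot K\Bigr)+C .\end{aligned}$$
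The first term is $(2r-1)d$ plus a constant. We have $|\xi_{ij}\cdot H|\le2s\sqrt{H^2}$, and $H^\perp$ is negative definite. Hence each bracket in the last sum is at most $2s^2+C(s+1)$.

Finally, Lemma 1.1(5) applied to $F_j^\vee\otimes F_i^{\vee\vee}(K)$ gives
$$\dim\operatorname{Hom}(F_j,F_i(K))\le r_ir_j\bigl(2s^2+C(s+1)\bigr).$$
Adding these bounds proves the lemma. ∎

**Lemma 1.3.** *Let $A$ be nef and big. One can choose the ample divisor $H$ so that for every $b\in\mathbb R$ and $d\geq0$, the $F\in\mathfrak M_d$ satisfying exactly one of the conditions $\delta_A(F)\le b$ and $\delta_H(F)<0$ form a set of dimension at most $(2r-\frac12)d+C$.*

*Proof.* The statement depends only on the ray of $H$. We take $H=A+\epsilon H_0$, with $H_0$ ample and $\epsilon\in(0,1]$ rational.

The quadratic forms $Q(\xi)=2(\xi\cdot H)^2/H^2-\xi^2$ are positive definite, uniformly for $0\le\epsilon\le1$. Suppose $F$ has a filtration with torsion free factors, with all $\Delta_i\ge0$ and all $|\xi_i\cdot H|\le s\sqrt{H^2}$. By (1.2),
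$$\sum r_iQ(\xi_i)\le2rs^2+\Delta(F)/r.$$
So there is a $\kappa$, independent of $\epsilon$, $s$ and $d$, such that every step $G$ of the filtration satisfies
$$|\eta_G\cdot(H-A)|\le\kappa\epsilon\,(s+\sqrt d+1)\sqrt{H^2}.\tag{1.3}$$
We fix $\epsilon$ with $8r\kappa\epsilon\le1$. By Lemma 1.2, it is enough to show that each $F$ in question has a filtration as in that lemma with
$$s\le2\kappa\epsilon\sqrt d+C.\tag{1.4}$$

Suppose first that $\delta_A(F)\le b$ and $\delta_H(F)\ge0$. If $\delta_H(F)=0$, we can take $s=0$. Otherwise take the Harder–Narasimhan filtration and put $s=\max|\xi_i\cdot H|/\sqrt{H^2}$. Its first or its last proper step $G$ satisfies
$$s\sqrt{H^2}\le\eta_G\cdot H\le b+|\eta_G\cdot(H-A)|.$$
Now (1.3) gives (1.4).

Suppose next that $\delta_H(F)<0$ and $\delta_A(F)>b$. Among the saturated $G$ with $\eta_G\cdot A\ge-|b|$, choose one for which the negative number $\eta_G\cdot H$ is largest. We claim that $\Delta(G)\ge0$ and $\Delta(F/G)\ge0$. Otherwise Lemma 1.1(4) gives either a subsheaf of $G$ of smaller rank and larger $A$- and $H$-slopes, or a torsion free quotient of $F/G$ of smaller rank and smaller $A$- and $H$-slopes. That subsheaf, or the kernel of the map from $F$ to that quotient, contradicts the choice of $G$.

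Put $s=|\eta_G\cdot H|/\sqrt{H^2}$. Then $s\sqrt{H^2}\le|b|+|\eta_G\cdot(H-A)|$, and (1.3) applied to $G\subset F$ gives (1.4). Now refine $G\subset F$ by the Harder–Narasimhan filtrations of $G$ and $F/G$. Since $F$ is stable, the factors of $G$ have $\xi_i\cdot H<0$ and those of $F/G$ have $\xi_i\cdot H>0$. In each group $\sum r_i|\xi_i\cdot H|=s\sqrt{H^2}$, so the refined filtration has the required slopes. ∎

**Definition 1.4.** Let $Z$ be an effective divisor on $S$. A sheaf $F\in\mathfrak M_d$ is *$Z$-good* if it is $\mu$-stable and $\operatorname{Hom}(F^{\vee\vee},F^{\vee\vee}(K+Z))_0=0$.

The condition depends only on $F^{\vee\vee}$. By Serre duality it implies
$$\operatorname{Ext}^2(F,F(-Z))_0=\operatorname{Ext}^2(F,F)_0=0.$$

**Lemma 1.5.** *The $Z$-good sheaves form a smooth open substack of $\mathfrak M_d$ of dimension $e(d)$. There is a $\lambda<2r$ such that, for each $b$, the sheaves with $\delta_H\le b$ that are not $Z$-good form a set of dimension at most $\lambda d+C$. In particular $\dim\mathfrak M^{ss}_d\le2rd+C$ for all $d$.*

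*Proof.* Over a dense open subset of a reduced base, double duals commute with restriction to fibers. So goodness is a constructible condition.

Consider a family $\mathcal F$ over a discrete valuation ring. A non-zero traceless twisted endomorphism on the generic fiber extends, after scaling, to a section of $\mathcal End(\mathcal F)^{\vee\vee}(K+Z)$ not divisible by the uniformizer. This section is non-zero on the locally free locus of the special fiber $F_0$, and its restriction extends to $F_0^{\vee\vee}$. Hence goodness is open. Smoothness follows from Lemma 1.1(1).

The sheaves with $0\le\delta_H\le b$ are covered by Lemma 1.2 with $s$ fixed. Take $\lambda\ge2r-1\geq r+1$ in Lemma 1.1(3). By (1.1), the $\mu$-stable $F$ that are not good and have $\operatorname{length}(F^{\vee\vee}/F)=\ell$ form a set of dimension at most
$$\lambda(d-\ell)+C+(r+1)\ell\le\lambda d+C.$$
The last assertion follows, since $\mathfrak M_d^{ss}$ is empty for $d\ll0$. ∎

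## 2. Irreducibility of the moduli of framed sheaves

Throughout this section $Z$ is a non-zero effective divisor on $S$, possibly reducible and non-reduced, and good means $Z$-good. We show that the stable sheaves with a prescribed restriction to $Z$ form an irreducible family.

The induction on components by elementary modifications is that of [GL1, GL2] and [OG]; see also [HL1, Chapter 9]. To run it we need degenerations that leave the restriction to $Z$ unchanged. The first step is to move the singularities off $Z$. The idea is that a singularity costs at most $r-1$ parameters, while a singularity confined to a curve costs at least $r$.

**Proposition 2.1.** *For every integer $c$ there is an $N$ with the following property. If $d\ge N$ and $\mathfrak Y\subset\mathfrak M^{ss}_d$ is an irreducible closed substack of dimension at least $2rd-c$, then $\mathfrak Y$ contains an irreducible locally closed substack $\Sigma$ with*
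$$\dim\Sigma\ge\dim\mathfrak Y-(r-1),$$
*all of whose members are good and fail to be locally free at some point of $S-Z$.*

*Proof.* We start with an observation, valid for large $d$.

$(*)$ *Let $U\subset S$ be open. If one member of $\mathfrak Y$ is not locally free on $U$, then there is a $\Sigma$ as in the statement, with $U$ in place of $S-Z$.*

Indeed, on a smooth chart $T$ of $\mathfrak Y$ the family is the cokernel of a map of vector bundles of ranks $a$ and $a+r$. The locus in $T\times U$ where this map drops rank is non-empty, so it has codimension at most $r+1$. Its fibers over $T$ are finite, so its image has codimension at most $r-1$. For large $d$, Lemma 1.5 shows that the general member of a largest component of this image is good. This proves $(*)$.

We now use induction on $c$. For $c\ll0$ the statement is empty, by Lemma 1.5. By $(*)$ it suffices to derive a contradiction from the assumption that every member of $\mathfrak Y$ is locally free on $S-Z$.

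For large $d$ the general member of $\mathfrak Y$ is $\mu$-stable. So the image of $\mathfrak Y$ in the moduli scheme is a closed set of dimension $\dim\mathfrak Y$. By Lemma 1.1(2) it contains the class of a sheaf that is not locally free. The polystable sheaf of this class is a specialization of every sheaf in the class. It therefore lies in $\mathfrak Y$ and is not locally free.

Apply $(*)$ with $U=S$. After shrinking $\Sigma$, the double duals of its members form a flat family, and $F^{\vee\vee}/F$ has constant length $\ell\ge1$. Let $\mathfrak Y'\subset\mathfrak M^{ss}_{d-\ell}$ be the closure of the set of these double duals. By our assumption $F^{\vee\vee}/F$ is supported on $Z$, so (1.1) gives
$$\dim\mathfrak Y'\ge2rd-c-(r-1)-r\ell=2r(d-\ell)-(c-1)+r(\ell-1).$$
Since $\dim\mathfrak Y'\le2r(d-\ell)+C$, the length $\ell$ is bounded in terms of $c$. For large $d$ the induction hypothesis therefore applies to $\mathfrak Y'$. It yields a $\mu$-stable $G\in\mathfrak Y'$ that is not locally free at some point $p\notin Z$.

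Choose a family $\mathcal G$ over a smooth pointed curve $(T,0)$ with $\mathcal G_0=G$, which over $T-0$ is the family of double duals of a family $\mathcal F$ in $\Sigma$. By properness of the Quot scheme, $\mathcal G/\mathcal F$ extends to a quotient of $\mathcal G$ flat over $T$. This quotient is still supported on $Z\times T$. The special fiber $\mathcal F_0\subset G$ of its kernel is $\mu$-stable, so it lies in $\mathfrak Y$. But $\mathcal F_0$ agrees with $G$ near $p$, a contradiction. ∎

For a projective scheme $Y$ with a line bundle $L$, let $\mathfrak B(Y)$ be the stack of rank $r$ vector bundles on $Y$ with an identification of their determinant with $L$. If $\dim Y=1$ there are no obstructions, and $\mathfrak B(Y)$ is smooth of dimension $-(r^2-1)\chi(\mathcal O_Y)$.

Fix $V\in\mathfrak B(Z)$, with determinant $L|_Z$. A *framing* of $F\in\mathfrak M_d$ is an isomorphism $F|_Z\cong V$ compatible with the determinants (compare [HL2]). A framed sheaf is locally free along $Z$. The stack $\mathfrak F_d$ of framed sheaves is the fiber over $V$ of the restriction morphism
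$$\rho:\{F\in\mathfrak M_d\text{ locally free along }Z\}\longrightarrow\mathfrak B(Z).$$
Let $\mathfrak F^g_d\subset\mathfrak F_d$ be the good part, which is of finite type. Put
$$f(d)=e(d)+(r^2-1)\chi(\mathcal O_Z)=-\chi(F,F(-Z))_0 .$$

Let $\Gamma$ be the kernel of $\det:\operatorname{Aut}V\to H^0(\mathcal O_Z)^*$. This map is onto, since on scalars it is the $r$-th power map. Hence $\dim\Gamma=\dim\operatorname{Aut}V-h^0(\mathcal O_Z)$, and every $F$ with $F|_Z\cong V$ admits a framing. Thus $\mathfrak F_d$ is a $\Gamma$-torsor over the locally closed substack $\{F: F|_Z\cong V\}$ of $\mathfrak M_d$.

**Lemma 2.2.**

1. *Every component of $\mathfrak F_d$ through $F$ has dimension at least $f(d)$ and at most $f(d)+\dim\operatorname{Hom}(F,F(K+Z))_0$.*
2. *The morphism $\rho$ is smooth at good sheaves. In particular $\mathfrak F^g_d$ is smooth of dimension $f(d)$.*
3. *The morphism $F\mapsto F|_Z$, from the stack of all good sheaves to the stack of coherent sheaves on $Z$, has fibers of dimension at most $f(d)+h^0(\mathcal O_Z)$.*

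*Proof.* The lower bound in (1) follows from Lemma 1.1(1) and the smoothness of $\mathfrak B(Z)$. Consider
$$0\to F(-Z)\to F\to F|_Z\to0.$$
It shows that $\mathfrak F_d$ has tangent space $\operatorname{Ext}^1(F,F(-Z))_0$ and infinitesimal automorphisms $\operatorname{Hom}(F,F(-Z))_0$. With Serre duality this gives the upper bound. It also shows that the cokernel of $d\rho$ injects into $\operatorname{Ext}^2(F,F(-Z))_0$, which proves (2).

The morphism in (3) is defined because the restriction of a flat family of torsion free sheaves to a Cartier divisor is flat. Its fiber over a sheaf $W$ consists of the good $F$ with isomorphisms $\varphi:F|_Z\cong W$ and $\det F\cong L$, subject to no compatibility. The first order deformations of $(F,\varphi)$ form the space
$$\operatorname{Ext}^1(F,F(-Z))=\operatorname{Ext}^1(F,F(-Z))_0\oplus H^1(\mathcal O_S(-Z)).$$
The first summand has dimension $f(d)$. The determinant stays constant exactly when the second component maps to zero in $H^1(\mathcal O_S)$, which leaves $h^0(\mathcal O_Z)-1$ parameters. The isomorphism $\det F\cong L$ adds one more. ∎

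In the next lemmas we write $P=\mathcal O_S(-mH)^{\oplus(r-1)}$ and $L'=L\otimes\det P^{-1}$, with $m$ large. Since $Z$ is a curve, $r-1$ general sections of $V(mH)$ are everywhere independent. They give an exact sequence
$$0\to P|_Z\to V\to L'|_Z\to0,\tag{2.1}$$
whose quotient is identified by means of $\det V\cong L|_Z$.

**Lemma 2.3.** *For large $d$ the good locally free framed sheaves form a non-empty dense open subset of the $\mu$-stable part of $\mathfrak F_d$.*

*Proof.* Let $I$ be the ideal of so many general points of $S-Z$ that $\operatorname{Hom}(P,I\otimes L'(K+Z))=0$. Then $\operatorname{Ext}^2(I\otimes L',P(-Z))=0$. Hence (2.1) is the restriction of an extension $F_0$ of $I\otimes L'$ by $P$.

Put $b=\max(\delta_H(F_0),0)$. Passing to subsheaves of $F_0$ of finite colength shows that the open set $\{\delta_H\le b\}\subset\mathfrak F_d$ is non-empty for large $d$. Its components have dimension at least $f(d)$. The part that is not good has dimension at most $\lambda d+C+\dim\Gamma$, by Lemma 1.5. So $\mathfrak F_d^g$ is non-empty and dense in this open set for large $d$.

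By (1.1), the good framed sheaves with $\operatorname{length}(F^{\vee\vee}/F)=\ell\ge1$ form a set of dimension at most $f(d-\ell)+(r+1)\ell<f(d)$. ∎

**Lemma 2.4.** *For large $d$ every connected component of $\mathfrak F^g_d$ contains a sheaf that is not locally free.*

*Proof.* Let $\mathfrak N_d=[\mathfrak F_d^g/\Gamma]$ be the stack of good sheaves with $F|_Z\cong V$. It is smooth of dimension $n(d)=f(d)-\dim\Gamma$. A connected component of $\mathfrak F_d^g$ maps onto a connected component $\mathfrak K$ of $\mathfrak N_d$.

Let $\mathfrak Y$ be the closure of $\mathfrak K$ in $\mathfrak M^{ss}_d$. Since $2rd-n(d)$ is constant, Proposition 2.1 gives $\Sigma\subset\mathfrak Y$ with $\dim\Sigma\ge n(d)-(r-1)$. We have $\mathfrak Y\cap\mathfrak N_d=\mathfrak K$, so it suffices to show that some member of $\Sigma$ restricts to $V$.

In the stack of coherent sheaves on $Z$, the point $V$ is locally closed of dimension $-\dim\operatorname{Aut}V$. Let $\partial$ be its complement in its closure. Then $\dim\partial\le-\dim\operatorname{Aut}V-1$, and every member of $\mathfrak Y$ restricts to $V$ or to a point of $\partial$. By Lemma 2.2(3), for every $d'$,
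$$\dim\{F\in\mathfrak M_{d'}\text{ good}:F|_Z\in\partial\}\le n(d')-1.\tag{2.2}$$

For $F\in\Sigma$, let $F^+$ be the sheaf equal to $F$ near $Z$ and to $F^{\vee\vee}$ on $S-Z$. It is good, it has the same restriction to $Z$ as $F$, and $F^+/F$ has some length $\ell\ge1$. By (2.2) and (1.1), the members of $\Sigma$ with restriction in $\partial$ form a set of dimension at most
$$\max_{\ell\ge1}\ \bigl(n(d-\ell)-1+(r+1)\ell\bigr)=n(d)-r<\dim\Sigma .$$
Hence some member of $\Sigma$ restricts to $V$. ∎

**Lemma 2.5.** *Let $F,F'\in\mathfrak F^g_d$. There are subsheaves $F_1\subset F$ and $F_1'\subset F'$ of the same finite colength $\ell$, with quotients supported in $S-Z$, that lie in the same connected component of $\mathfrak F^g_{d+\ell}$.*

*Proof.* Take $m$ so large that (2.1) exists and that $F(mH-Z)$ and $F'(mH-Z)$ are globally generated with $H^1=0$. The map $P|_Z\to V$ then lifts to $P\to F$, and a general lift is injective on fibers outside a finite subset of $S-Z$.

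The cokernel of this lift is torsion free. Indeed its torsion has finite length, and so would lift to $F$ because $\operatorname{Ext}^1(\mathbb C_p,P)=0$. The isomorphism $\det F\cong L$ identifies the cokernel with $I\otimes L'$ for an ideal $I$ of finite colength. The resulting extension restricts to (2.1) under the framing $\varphi$ of $F$.

In the same way $(F',\varphi')$ gives an ideal $I'$. It has the same colength as $I$, since $c_2(F)=c_2(F')$. Put $Q=(I\cap I')\otimes L'$, and let $F_1$ and $F_1'$ be the preimages of $Q$ in $F$ and $F'$.

On $S\times\mathbb A^1$, with coordinate $t$, define
$$\mathcal F=\operatorname{coker}\bigl(P\to F_1\times_QF_1'\bigr),\qquad x\mapsto\bigl(tx,\,(t-1)x\bigr).$$
This is an extension of $Q$ by $P$, hence a flat family of torsion free sheaves with determinant $L$. Its fibers at $0$ and $1$ are $F_1$ and $F_1'$.

The map $(y,y')\mapsto(1-t)\varphi(y)+t\varphi'(y')$ descends to $\mathcal F|_{Z\times\mathbb A^1}$ and induces the identity on $P|_Z$ and on $L'|_Z$. It is therefore a framing, equal to $\varphi$ at $0$ and to $\varphi'$ at $1$. The good members form an open, hence connected, subset of $\mathbb A^1$ containing $0$ and $1$. ∎

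We can now prove the main result of this section.

**Theorem 2.6.** *For any $(S,H,L,r,Z,V)$ there is an $N$ such that for $d\ge N$ the moduli space of $\mu$-stable framed sheaves is non-empty and irreducible of dimension $f(d)$. Its general member is locally free.*

*Proof.* By Lemmas 2.2 and 2.3 it suffices to show that $\mathfrak F_d^g$ is connected. Let $\Pi_d$ be the finite set of its connected components.

Let $\mathfrak K\in\Pi_d$. The quotients $F\to\mathbb C_p$ with $F\in\mathfrak K$ and $p\in S-Z$ form a space that is proper over $\mathfrak K\times(S-Z)$, with non-empty connected fibers. This space is connected, and the kernels form a flat family of good framed sheaves over it. They therefore lie in a single component $\tau(\mathfrak K)\in\Pi_{d+1}$. By iteration, every subsheaf of colength $\ell$ of a member of $\mathfrak K$, with quotient supported in $S-Z$, lies in $\tau^\ell(\mathfrak K)$.

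A good framed sheaf that is not locally free has colength one in another good framed sheaf, contained in its double dual. So by Lemma 2.4 there is a $d_0$ such that $\tau:\Pi_d\to\Pi_{d+1}$ is onto for all $d\ge d_0$. By Lemma 2.5 any two elements of $\Pi_{d_0}$ have the same image under some power of $\tau$. Since $\Pi_{d_0}$ is finite, $\Pi_d$ has one element for all large $d$. ∎

## 3. Vector bundles on singular surfaces

We now let $X$ be any projective scheme whose irreducible components all have dimension two. We fix a very ample $\mathcal O_X(1)$ and a line bundle $L$. We will fiber $\mathfrak B(X_{\rm red})$ over the stack of bundles on a curve, in such a way that the fibers consist of framed bundles.

Choose a resolution
$$\pi:S=S_1\sqcup\dots\sqcup S_k\to X_{\rm red}$$
that is the blow-up of an ideal sheaf $J$, with one $S_j$ for each component of $X$. Let $D\subset X_{\rm red}$ be the subscheme defined by $J$, and write $J\mathcal O_S=\mathcal O_S(-Z)$. After multiplying $J$ by the ideal of a general hyperplane section, $D$ has dimension one and each $Z_j=Z\cap S_j$ is non-zero. After replacing $J$ by a high power, Serre's theorems give
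$$\pi_*\mathcal O_S(-nZ)=J^n,\qquad R^1\pi_*\mathcal O_S(-nZ)=0\qquad(n\ge1).\tag{3.1}$$
The following is a version of Milnor patching.

**Lemma 3.1.** *Restriction gives an isomorphism $\mathfrak B(X_{\rm red})\cong\mathfrak B(S)\times_{\mathfrak B(Z)}\mathfrak B(D)$.*

*Proof.* By (3.1) the sequence
$$0\to\mathcal O_{X_{\rm red}}\to\pi_*\mathcal O_S\oplus\mathcal O_D\to\pi_*\mathcal O_Z\to0$$
is exact. This and (3.1) persist after taking the product with a parameter scheme, which we suppress. Tensoring with $\mathcal Hom(E,E')$ shows that restriction is fully faithful on bundles of any rank. The rank one case takes care of the determinants.

It remains to show that every triple $(\tilde E,\,V,\,\tilde E|_Z\cong\pi^*V)$ is trivial locally over $X_{\rm red}$. Away from $D$ this is clear. Near a point of $D$ we may assume $V$ is trivial. Then $\tilde E(-Z)/\tilde E(-nZ)$ is an iterated extension of sheaves $\mathcal O_Z(-iZ)$ with $i\ge1$. These have $R^1\pi_*=0$, by (3.1) and because the fibers of $\pi$ have dimension at most one.

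The theorem on formal functions now gives $R^1\pi_*\tilde E(-Z)=0$ near the point. So a basis of $V$ lifts to sections of $\tilde E$. They form a basis along the fiber of $\pi$, and hence over a neighborhood of the point. ∎

**Lemma 3.2.** *The stack $\mathfrak B(D)$ is irreducible. For every $c$ it has an open substack of finite type whose complement has codimension at least $c$.*

*Proof.* The open substacks $\mathfrak U_m=\{V:H^1(V(m-1))=0\}$ increase with $m$ and cover $\mathfrak B(D)$. For $V\in\mathfrak U_m$ the bundle $V(m)$ is globally generated, by Castelnuovo–Mumford regularity. So $V$ is an extension of $L|_D((r-1)m)$ by $\mathcal O_D(-m)^{\oplus(r-1)}$, as in (2.1). These extensions are parametrized by a vector space. Hence each non-empty $\mathfrak U_m$ is irreducible and of finite type, and $\mathfrak B(D)$ is irreducible.

Let $\nu:D'\to D$ be the disjoint union of the normalizations $D_i'$ of the one-dimensional components of $D_{\rm red}$. The map $\mathcal O_D\to\nu_*\mathcal O_{D'}$ has cokernel of finite length. So $H^1(\mathcal End(V)_0)\to H^1(\mathcal End(\nu^*V)_0)$ is onto, and $\mathfrak B(D)\to\mathfrak B(D')$ is smooth.

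On a smooth curve of genus $g$, the Harder–Narasimhan stratum with ranks $r_i$ and slopes $\mu_1>\mu_2>\cdots$ has codimension $\sum_{i<j}r_ir_j(\mu_i-\mu_j+g-1)$. Therefore, for $V$ outside a subset of codimension at least $c$, the bundles $\nu^*V$ form a bounded family.

Now $\mathcal O_D$ has a finite filtration in which each factor either has finite length or contains some $\nu_*\mathcal O_{D_i'}(-a)$ with finite colength. Serre vanishing for a bounded family on $D'$ then shows that all these $V$ lie in a single $\mathfrak U_m$. ∎

For $E\in\mathfrak B(X)$ let $E_j$ be its pull-back to $S_j$. Let $A_j$ and $L_j$ be the pull-backs of $\mathcal O_X(1)$ and $L$. For $\mathbf d=(d_1,\dots,d_k)$ and $b\in\mathbb R$ we put
$$\mathfrak B(\mathbf d,b)=\{E\in\mathfrak B(X): c_2(E_j)=d_j\text{ and }\delta_{A_j}(E_j)\le b\text{ for all }j\}.$$
The number $\delta_{A_j}(E_j)$ can be computed on the normalization $X_j$ of the $j$-th component, where $A_j$ is ample. So $\mathfrak B(\mathbf d,b)$ is an open substack. For $b=0$ it consists of the bundles that are $\mu$-semistable on every $X_j$, and for $b=-1/r$ of those that are $\mu$-stable on every $X_j$.

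If $m_j$ is the multiplicity of $X$ along its $j$-th component, the expected dimension is
$$e_X(\mathbf d)=\sum_jm_j\bigl(2rd_j-(r-1)L_j^2\bigr)-(r^2-1)\chi(\mathcal O_X).$$

Let $\mathfrak n$ be the nilradical of $\mathcal O_X$, and put $\mathcal N_i=\mathfrak n^i/\mathfrak n^{i+1}$ for $i\geq0$. Fix $m\ge1$ such that all $\mathcal N_i(m)$ are globally generated. Let $Z_j'$ be the sum of $Z_j$ and a member of $|mA_j|$. Choose an ample $H_j$ on $S_j$ by applying Lemma 1.3 to $A_j$. We call $E$ *good* if each $E_j$ is $Z_j'$-good with respect to $H_j$. Each $E_j$ is then also $Z_j$-good.

**Lemma 3.3.**

1. *If $\mathcal N$ is a coherent sheaf on $X$ with generic lengths $n_j$, then*
$$\chi(\mathcal End(E)_0\otimes\mathcal N)=(r^2-1)\chi(\mathcal N)-\sum n_j\Delta(E_j).$$
*In particular $\chi(\mathcal End(E)_0)=-e_X(\mathbf d)$.*
2. *On $\mathfrak B(\mathbf d,b)$ the numbers $\dim\operatorname{Hom}(E_j,E_j(K_{S_j}+Z_j'))_0$ and $h^2(\mathcal End(E)_0\otimes\mathcal N_i)$ are bounded independently of $\mathbf d$. They vanish if $E$ is good.*

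*Proof.* Both sides of (1) are additive in $\mathcal N$. The Grothendieck group of coherent sheaves on $X$ is generated by the direct images of the structure sheaves of the $S_j$, of smooth curves and of points. For these the formula is Riemann–Roch.

Since $A_j$ is big, $aA_j-K_{S_j}-Z_j'$ is effective for some $a$. So the first space in (2) embeds in $H^0(X_j,\mathcal End(E)(a))$, which is bounded by Lemma 1.1(5). By (3.1) and Serre duality, the direct sum over $j$ of these spaces is dual to $H^2(\mathcal End(E)_0\otimes J(-m))$.

There is a map from a finite sum of copies of $J(-m)$ to $\mathcal N_i$ whose cokernel is supported on $D$. After tensoring with $\mathcal End(E)_0$ it induces a surjection on $H^2$. This proves (2). ∎

The principal result of the note is the following.

**Theorem 3.4.** *Let $X$ be a complex projective scheme all of whose irreducible components have dimension two. Let $L\in\operatorname{Pic}(X)$, $r\ge2$, $b\in\mathbb R$ and $c\ge4$. There is an $N$ such that, whenever all $d_j\ge N$, the stack $\mathfrak B(\mathbf d,b)$ is non-empty and irreducible of dimension $e_X(\mathbf d)$. It is normal, locally factorial and a local complete intersection, and it is smooth outside a closed set of codimension at least $c$.*

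*Proof.* Write $\mathfrak B=\mathfrak B(\mathbf d,b)$, and let $\mathfrak B^g$ be its good part. By Lemma 3.3, $\mathfrak B^g$ is smooth of dimension $e_X(\mathbf d)$. We will show that when all $d_j$ are large,
$$\mathfrak B^g\text{ is non-empty and irreducible, and }\dim(\mathfrak B-\mathfrak B^g)\le e_X(\mathbf d)-c.\tag{3.2}$$

Assume first that $X$ is reduced, and consider the restriction $q:\mathfrak B\to\mathfrak B(D)$. By Lemma 3.1 its fiber over $V$ is the product over $j$ of the stacks of bundles on $S_j$ with $c_2=d_j$ and $\delta_{A_j}\le b$, framed along $Z_j$ by $\pi^*V$. Let $f_j$ be the function $f$ of §2 for $(S_j,Z_j)$. Since $\chi(\mathcal O_S(-Z))=\chi(J)$, we have
$$e_X(\mathbf d)=\dim\mathfrak B(D)+\sum f_j(d_j).$$
By Lemmas 2.2(1) and 3.3(2), there is a constant $C_1$, independent of $V$ and $\mathbf d$, such that the $j$-th factor of the fiber has dimension at most $f_j(d_j)+C_1$.

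By Lemma 3.2, choose an open $\mathfrak U\subset\mathfrak B(D)$ of finite type whose complement has codimension at least $c+kC_1$. The preimage of this complement has dimension at most $e_X(\mathbf d)-c$.

For $V\in\mathfrak U$ the groups $\operatorname{Aut}(\pi^*V)$ have bounded dimension. By Lemmas 1.3 and 1.5, the part of the $j$-th factor that is not $Z_j'$-good then has dimension at most $\lambda d_j+C$. Here $\lambda<2r$, and $C$ is independent of $V\in\mathfrak U$. For large $d_j$ this is at most $f_j(d_j)-c-kC_1$, which proves the inequality in (3.2).

Next fix one $V$. By Lemma 2.3, for large $d_j$ the $Z_j$-good framed bundles on $S_j$ form a non-empty family of dimension $f_j(d_j)$. By Lemmas 1.3 and 1.5 its general member is $Z_j'$-good and has $\delta_{A_j}\le b$. Hence $\mathfrak B^g$ is non-empty.

To prove irreducibility, take an irreducible smooth chart of $\mathfrak B(D)$, and let $\Omega$ be the algebraic closure of its function field. As an abstract field $\Omega$ is isomorphic to $\mathbb C$. So Theorem 2.6 applies over $\Omega$ to the framings given by the generic bundle on $D$. For large $d_j$ the geometric generic fiber of $q|_{\mathfrak B^g}$ is therefore an open subset of an irreducible space.

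The morphism $q|_{\mathfrak B^g}$ is smooth by Lemmas 2.2(2) and 3.1, and $\mathfrak B(D)$ is irreducible. So every non-empty open subset of $\mathfrak B^g$ meets the generic fiber, and any two such subsets meet each other. This proves (3.2) for reduced $X$.

For general $X$, we factor $\mathfrak B(X)\to\mathfrak B(X_{\rm red})$ through the stacks of bundles on the subschemes defined by the powers of $\mathfrak n$. Write $H^p=H^p(\mathcal End(E)_0\otimes\mathcal N_i)$. At the $i$-th step the obstruction to lifting $E$ with determinant $L$ lies in $H^2$. If it vanishes, the lifts form a torsor under $H^1$, and each has automorphism group $H^0$.

By Lemma 3.3 the fibers of the composite, over bundles with all $\delta_{A_j}\le b$, have dimension at most $e_X(\mathbf d)-e_{X_{\rm red}}(\mathbf d)+C_2$, with $C_2$ independent of $\mathbf d$. Over the good locus each step is smooth and surjective with irreducible fibers. So (3.2) for $X$ follows from (3.2) for $X_{\rm red}$, with $c+C_2$ in place of $c$.

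Finally, the versal deformation of $E$ in $\mathfrak B(X)$ is cut out of a smooth germ of dimension $h^1(\mathcal End(E)_0)$ by $h^2(\mathcal End(E)_0)$ equations. Hence every component of $\mathfrak B$ has dimension at least $e_X(\mathbf d)$. By (3.2), $\mathfrak B^g$ is dense. Thus $\mathfrak B$ is irreducible of dimension $e_X(\mathbf d)$, the equations form a regular sequence, and the singular locus has codimension at least $c$.

Normality follows from Serre's criterion. For factoriality we use Grothendieck's theorem [SGA2, XI.3.14] that a complete intersection local ring which is regular in codimension $\le3$ is factorial. This way of treating line bundles near the singularities of the moduli space is used by Li [Li] for smooth surfaces. ∎

*Proof of the main theorem.* Let $X$ be integral, with normalization $\nu:X_1\to X$. Slope stability on $X$ is defined by the normalized second coefficient $\hat\mu$ of the Hilbert polynomial, and the moduli scheme exists by [Si].

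Saturated subsheaves $G\subset E$ and $G_1\subset\nu^*E$ correspond through their generic fibers. Fix a non-zero section of the conductor twisted by some $\mathcal O_X(a)$. It gives inclusions
$$\nu_*G_1(-a)\subset G\subset\nu_*G_1,$$
and likewise for $E$ itself. So $\hat\mu(G)-\hat\mu(E)$ and $\hat\mu(G_1)-\hat\mu(\nu^*E)$ differ by a bounded amount. Hence there are $b_1<b_2$, independent of $d$, with
$$\mathfrak B(d,b_1)\subset\{\mu\text{-stable bundles with }c_2=d\}\subset\mathfrak B(d,b_2).$$
By Theorem 3.4, for large $d$ the middle term is a non-empty open substack of $\mathfrak B(d,b_2)$ and has all the asserted properties. It is a gerbe over the moduli scheme, banded by the $r$-th roots of unity. So the moduli scheme has these properties too. ∎

**Corollary 3.5.** *Let $\mathcal X\to T$ be a flat projective family over a smooth pointed curve $(T,0)$ with $\mathcal X_0=X$, and suppose $L$ extends to a line bundle $\mathcal L$ on $\mathcal X$. Let $N$ be as in Theorem 3.4 and let all $d_j\ge N$. Then the stack of bundles on the fibers with determinant $\mathcal L$ is flat over $T$ at every point of $\mathfrak B(\mathbf d,b)$. In particular every $E\in\mathfrak B(\mathbf d,b)$ is a limit of vector bundles on the nearby fibers.*

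*Proof.* Put $h^i=h^i(\mathcal End(E)_0)$. The relative versal deformation ring of $E$ is the quotient of $\widehat{\mathcal O}_{T,0}[[x_1,\dots,x_{h^1}]]$ by $h^2$ elements. By Theorem 3.4 their reductions modulo the maximal ideal of $\widehat{\mathcal O}_{T,0}$ form a regular sequence. The quotient is therefore flat over $\widehat{\mathcal O}_{T,0}$. ∎

**Remarks.** 1. The main theorem does not extend to torsion free sheaves, as a count in the manner of Iarrobino [Ia] shows. Let $X$ be normal, with a point of multiplicity $\sigma\ge5$ and maximal ideal $\mathfrak m$. Fix a $\mu$-stable bundle $E$. The subspaces of half dimension in $\mathfrak m^nE/\mathfrak m^{n+1}E$ give pairwise non-isomorphic stable subsheaves of $E$. They have colength $\ell=r\sigma n^2/2+O(n)$ and depend on $(r\sigma n)^2/4+O(n)$ parameters. This number is asymptotic to $r\sigma\ell/2$, whereas the expected dimension grows like $2r\ell$.

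2. Our $N$ is not effective, because Lemma 2.5 gives no bound on the colength needed to join two components. We also use characteristic zero, in Lemma 1.1 and in splitting off traces. It would be useful to remove both restrictions.
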